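\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\db}{\,\bar{\mathrm{d}}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\nf}{\|\vec f\,\|}

\begin{document}

\title[A Lacey--Thiele theorem for bilinear Fourier integral operators]{A Lacey--Thiele theorem for bilinear Fourier integral operators in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the operators $\int f(\gamma_1(x,t))\,g(\gamma_2(x,t))\,K(x,t)\dd t$, where $x,t\in\R^n$, $K$ is a compactly supported Calder\'on--Zygmund kernel and $(\gamma_1,\gamma_2)$ is a non-degenerate real-analytic pair, map $L^p\times L^q$ into $L^r$ for $2<p,q<\infty$, $1<r<2$ and $\frac1p+\frac1q=\frac1r$. Neither curvature nor flatness is assumed. The result covers bilinear Fourier integral operators whose amplitudes are singular along a variable subspace, and local bilinear Hilbert transforms on real-analytic Riemannian manifolds and on Lie groups. It is false for $C^\infty$ pairs.
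\end{abstract}

\maketitle

\section{Introduction}

Let $\db\xi=(2\pi)^{-n}\dd\xi$ and $\widehat f(\xi)=\int f(x)e^{-ix\cdot\xi}\dd x$. A \emph{bilinear Fourier integral operator} with amplitude $\sigma$ and phases $\varphi_1,\varphi_2$ has the form
\begin{equation}\label{eq:FIO}
T_\sigma^{\varphi_1,\varphi_2}(f,g)(x)=\iint\sigma(x,\xi,\eta)\widehat f(\xi)\widehat g(\eta)e^{i\varphi_1(x,\xi)+i\varphi_2(x,\eta)}\db\xi\db\eta .
\end{equation}
Following work of L.~Grafakos and M.~Peloso \cite{GP}, S.~Rodr\'iguez-L\'opez, D.~Rule and W.~Staubach \cite{RRS} extended the theorem of Seeger, Sogge and Stein \cite{SSS} to these operators. For non-degenerate phases and amplitudes in $S^m_{1,0}$ with compact $x$-support, they obtained $L^p\times L^q\to L^r$ bounds when $m\le-(n-1)(|\frac1p-\frac12|+|\frac1q-\frac12|)$. Global versions and better orders appear in \cite{RRS2,KMT}. These results carry the Coifman--Meyer theory over to variable phases, and they require every frequency derivative of $\sigma$ to gain a factor $(1+|\xi|+|\eta|)^{-1}$.

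This excludes the bilinear Hilbert transform $\mathrm{p.v.}\int f(x+t)g(x-t)\dd t/t$, whose amplitude is singular along a line. M.~Lacey and C.~Thiele \cite{LT1} proved that it is bounded for $2<p,q<\infty$ and $1<r<2$, and later enlarged this range \cite{LT2}. Their operator depends on the affine structure of the line. The smallest natural class which contains it and is stable under changes of variables consists of the operators
\begin{equation}\label{eq:T}
T(f,g)(x)=\int_{\R^n}f(\gamma_1(x,t))\,g(\gamma_2(x,t))\,K(x,t)\dd t,\qquad x\in\R^n,
\end{equation}
where $K(x,t)=\int a(x,\theta)e^{-it\cdot\theta}\db\theta$ and $a\in S^0_{1,0}$. For $\gamma_1=\kappa_1(x)+t$ and $\gamma_2=\kappa_2(x)+B(x)t$ this is \eqref{eq:FIO} with
\begin{equation}\label{eq:special}
\varphi_j(x,\xi)=\kappa_j(x)\cdot\xi,\qquad \sigma(x,\xi,\eta)=a(x,\xi+B(x)^T\eta).
\end{equation}
The goal of this paper is to prove the theorem of \cite{LT1} for \eqref{eq:T}, in every dimension and for every non-degenerate real-analytic pair $(\gamma_1,\gamma_2)$.

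Let us recall the earlier work. Linear singular Radon transforms were treated by M.~Christ, A.~Nagel, E.~Stein and S.~Wainger \cite{CNSW} under a curvature condition, and real-analytic ones by Stein and B.~Street \cite{SSt}. In the bilinear case with affine $\gamma_j$, general multipliers are studied in \cite{MTT}, $x$-dependent symbols with a fixed singular line in \cite{B}, and higher dimensions in \cite{DT,DPT}. Christ, X.~Li, T.~Tao and Thiele \cite{CLTT} inserted polynomial oscillations in dimension one. Translation invariant operators along plane curves go back to Li \cite{Li} and V.~Lie \cite{Lie1}. Curves with a linear term were considered by A.~Gaitan and Lie \cite{GL}, and the quadratic case left open there is the subject of \cite{Lie2}. For recent work on variable curves see \cite{GiP}. Single-scale smoothing estimates for curved planar webs are due to Christ \cite{C}; see also \cite{CZ}. We know of no earlier bound for \eqref{eq:T} with general nonlinear $\gamma_j$ when $n\ge2$.

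The difficulty can be seen on the Heisenberg group, for $\int f(x\exp t)\,g(x\exp(-t))K(t)\dd t$. The characters of the group are exact modulation symmetries of this operator, which rules out a proof by smoothing. On the other hand, a central frequency $\zeta$ behaves like a symmetry only at scales below $|\zeta|^{-1/2}$, and at larger scales the wave packets of the flat theory no longer fit the operator. For a general pair, the set of approximate symmetries at a given scale is a very eccentric region of phase space which bends with the position. It can be straightened only in coordinates that change from box to box.

In Section \ref{sec:main} we state the results, separate the exact symmetries from the remaining directions, and split the operator according to the frequency in the latter. The low frequency part is estimated in Section \ref{sec:low} by time-frequency analysis. In Section \ref{sec:high} we show that each high frequency sees only a bounded number of blocks of scales, and that on each block the operator is an almost orthogonal superposition of flat operators with polynomial oscillations. This step rests on a smoothing estimate, Theorem \ref{thm:smooth}. Section \ref{sec:counter} contains a $C^\infty$ counterexample, and Theorem \ref{thm:smooth} is proved in Section \ref{sec:smooth}.

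Our argument uses orthogonality in a way that confines it to the exponents of \cite{LT1}. We do not obtain the larger range of \cite{LT2}, nor do we treat phases in \eqref{eq:FIO} that are nonlinear in the frequency.

\section{Main results}\label{sec:main}

Throughout, $\chi$ denotes a smooth radial function, on a Euclidean space of any dimension, with $0\le\chi\le1$, $\chi=1$ on the unit ball and $\chi=0$ outside the ball of radius $2$. The spectrum of a function is the support of its Fourier transform.

\begin{defn}
A \emph{standard kernel} is a distribution $K(x,t)=\int a(x,\theta)e^{-it\cdot\theta}\db\theta$ on $\R^n\times\R^n$, where $|\partial_x^\alpha\partial_\theta^\beta a|\le C_{\alpha,\beta}(1+|\theta|)^{-|\beta|}$ for all $\alpha,\beta$. A family of standard kernels is \emph{bounded} if the $C_{\alpha,\beta}$ can be chosen uniformly.
\end{defn}

We use three familiar properties of these kernels.
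\begin{enumerate}[label=\textbf{K.\arabic*}]
\item\label{K1} For $t\ne0$ we have $|\partial_x^\alpha\partial_t^\beta K|\lesssim|t|^{-n-|\beta|}$, with rapid decay as $|t|\to\infty$.
\item\label{K2} The kernels $K(x,t)\chi(t/\ell)$ and $\ell^nK(x_0+\ell x,\ell t)\chi(t)$, $0<\ell\le1$, form a bounded family.
\item\label{K3} Compactly supported standard kernels are preserved by multiplication by smooth functions and by diffeomorphisms that preserve $\{t=0\}$. This holds uniformly when the functions, the maps and their inverses are bounded in $C^\infty$; see \cite[\S18.2]{H}.
\end{enumerate}
The other known results that we need are collected in the next theorem. Here and below $\|\Phi\|$ is the largest modulus of a coefficient of the polynomial $\Phi$.

\begin{thm}\label{thm:tools}
\leavevmode
\begin{enumerate}[label=\textup{\textbf{T.\arabic*}}]
\item\label{T1} If $\Phi$ is a real polynomial of degree at most $N$ and $\Omega$ is a convex subset of a fixed ball, then $|\int_\Omega e^{i\Phi}|\lesssim\|\Phi-\Phi(0)\|^{-1/N}$.
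\item\label{T2} For functions on $\R^2$ and real $b\neq0$,
\[
\Big|\iint f_1(x)f_2(y)f_3(x+y)e^{ib(x_1y_2-x_2y_1)}\dd x\dd y\Big|\lesssim|b|^{-1/2}\|f_1\|_2\|f_2\|_2\|f_3\|_2 .
\]
\item\label{T3} Suppose that, for all $2<p_i<\infty$ with $\sum1/p_i=1$, a trilinear form is $O(\prod|E_i|^{1/p_i})$ whenever $|f_i|\le1_{E_i}$. Then it is bounded on $L^{p_1}\times L^{p_2}\times L^{p_3}$ for these exponents.
\item\label{T4} If $F$ is real-analytic near $0\in\R^n$, $F(0)=0$ and $F'(0)=2I$, then there is a real-analytic $G$ with $G(0)=0$, $G'(0)=I$ and $G\circ F=2G$ near $0$.
\end{enumerate}
\end{thm}

\begin{proof}
For \ref{T1} see \cite[Proposition 2.1]{SW}. Statement \ref{T2} is a rescaling of the $L^2\times L^2\to L^2$ bound for twisted convolution \cite[Chapter 1]{F}. For \ref{T3} see \cite[Chapter 3]{T}. Statement \ref{T4} is a case of Poincar\'e's linearisation theorem \cite[Chapter 5]{A}.
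\end{proof}

\begin{defn}
A pair of smooth $\R^n$-valued maps $\gamma_1,\gamma_2$, defined near $\supp K$, is \emph{non-degenerate} if $\partial_t\gamma_1$ and $\partial_t\gamma_2$ are invertible on $\supp K$, and $\partial_x\gamma_1$, $\partial_x\gamma_2$ and $\partial(\gamma_1,\gamma_2)/\partial(x,t)$ are invertible on $\supp K\cap\{t=0\}$.
\end{defn}

For $\gamma_j=x+B_jt$ this is the usual requirement that $B_1$, $B_2$ and $B_1-B_2$ be invertible. We can now state the main theorem.

\begin{thm}\label{main}
Let $n\ge1$, let $K$ be a compactly supported standard kernel, and let $(\gamma_1,\gamma_2)$ be a non-degenerate real-analytic pair. If $2<p,q<\infty$, $1<r<2$ and $\frac1p+\frac1q=\frac1r$, then the operator \eqref{eq:T} satisfies
\[
\|T(f,g)\|_{L^r(\R^n)}\le C\|f\|_{L^p(\R^n)}\|g\|_{L^q(\R^n)}
\]
for all Schwartz functions $f$ and $g$.
\end{thm}

\begin{cor}
The following operators are bounded from $L^p\times L^q$ to $L^r$ for the same exponents.
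\begin{enumerate}[label=\textup{(\roman*)}]
\item The operator \eqref{eq:FIO} with the data \eqref{eq:special}, where $a\in S^0_{1,0}$ has compact $x$-support, $\kappa_1,\kappa_2,B$ are real-analytic near this support, and $\kappa_1'$, $\kappa_2'$, $B$, $\kappa_2'-B\kappa_1'$ are invertible on it.
\item The operator $\int_{T_xX}f(\exp_xv)\,g(\exp_x(-v))K(x,v)\dd v$ on a compact real-analytic Riemannian manifold $X$, where $K$ is standard in local coordinates and supported close to the zero section.
\item The operator $\int_{\mathfrak g}f(x\exp t)\,g(x\exp(-t))K(t)\dd t$ on a Lie group with left Haar measure, where $K$ is standard and supported close to $0\in\mathfrak g$.
\end{enumerate}
\end{cor}

\begin{proof}
In (i), Theorem \ref{main} applies to $K\chi(t)$. The rest of the kernel produces a bounded function of compact support, by H\"older's inequality in $t$. In (ii) and (iii) the maps $\gamma_j$ are analytic in local coordinates and $\partial_t\gamma_2=-\partial_t\gamma_1$ is invertible at $t=0$, where $\gamma_j(x,0)=x$. So the theorem gives local estimates. These are summed by H\"older's inequality over a finite cover in (ii), and over a boundedly overlapping cover by left translates of one neighbourhood in (iii).
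\end{proof}

We now begin the proof of Theorem \ref{main}. Put $(p_1,p_2,p_3)=(r',p,q)$, so that $2<p_i<\infty$ and $\sum1/p_i=1$, and write $\nf=\prod\|f_i\|_{p_i}$. By a partition of unity we may assume that $K$ is supported in an arbitrarily small neighbourhood of one point. If $t\ne0$ at that point, H\"older's inequality in $t$ suffices. Otherwise we take $x$ and $y=\gamma_1(x,t)$ as variables and write $\gamma_2=\phi(x,y)$ and $\Gamma(x)=\gamma_1(x,0)$. By \ref{K3}, the pairing of $T(f_2,f_3)$ with $f_1$ becomes
\begin{equation}\label{eq:Lambda}
\Lambda_K(f_1,f_2,f_3)=\iint f_1(x)f_2(y)f_3(\phi(x,y))\,K(x,y-\Gamma(x))\dd x\dd y
\end{equation}
with a new standard kernel $K$, and we must show that $|\Lambda_K|\lesssim\nf$. Non-degeneracy means that $\partial_x\phi$, $\partial_y\phi$, $\Gamma'$ and the differential of $x\mapsto\phi(x,\Gamma(x))$ are invertible.

We are free to change the variable of each $f_i$ separately. The coordinates in the next lemma are the canonical coordinates of web geometry \cite{AS}. This lemma is the only place where analyticity is used.

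\begin{lem}\label{lem:normal}
After such changes of variables, the base point is the origin, $\Gamma(0)=0$, and $\phi(x,y)=x+y+R(x,y)$, where
\begin{enumerate}[label=\textup{(\roman*)}]
\item $R(x,0)=R(0,y)=R(x,x)=0$;
\item $R$ takes values in $W=\{0\}\times\R^{n-d}$, for some $0\le d\le n$;
\item for some $N\ge2$ and every $\zeta\in W\setminus\{0\}$, the Taylor polynomial of order $N$ of $\zeta\cdot R$ at the origin is not zero.
\end{enumerate}
\end{lem}

\begin{proof}
Translate so that the base point is the origin and $\phi(0,0)=0$. Using $\phi(x,0)$ and $\phi(0,y)$ as new variables gives $\phi(x,0)=x$ and $\phi(0,y)=y$. Apply \ref{T4} to $F(x)=\phi(x,x)$ and change all three variables by $G$. This proves (i).

The vectors $\zeta$ with $\zeta\cdot R\equiv0$ form a subspace $V$, which a common linear change of variables turns into $\R^d\times\{0\}$. This proves (ii). The subspaces of those $\zeta$ for which $\zeta\cdot R$ has zero Taylor polynomial of order $N$ decrease with $N$, and by analyticity their intersection is $V$. Hence one of them equals $V$.
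\end{proof}

Write $x=(x',x'')\in\R^d\times\R^{n-d}$ and $z=(x,y)$. The matrices $L=\Gamma'(0)$ and $I+L$ are invertible. Fix an integer $k_1$ with $(\|L\|+2)2^{-k_1}\le\frac18$, and then a small $\epsilon_0>0$ depending only on $L$, $k_1$ and $n$. Call a smooth map $\Gamma\colon\R^n\to\R^n$ \emph{admissible} if $\|\Gamma'-L\|\le\epsilon_0$ everywhere and its higher derivatives are bounded. Estimates will be uniform over admissible maps with common bounds.

Multiplying $R$ and $\Gamma-Lx$ by cut-off functions with small support, we may assume that both are globally defined and compactly supported, with $\|DR\|\le\epsilon_0$ and $\|\Gamma'-L\|\le\epsilon_0/2$. We may also assume that $K$ is supported in $\{|x|,|t|\le\rho_0\}$, where $\rho_0$ will be chosen small. Each of the maps
\begin{equation}\label{eq:bilip}
z\mapsto(x,\,y-\Gamma(x)),\qquad z\mapsto(y,\,y-\Gamma(x)),\qquad z\mapsto(\phi(z),\,y-\Gamma(x))
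\end{equation}
is bi-Lipschitz. H\"older's inequality therefore gives, for any locally integrable kernel,
\begin{equation}\label{eq:trivial}
|\Lambda_K(f_1,f_2,f_3)|\lesssim\nf\int\sup_x|K(x,t)|\dd t .
\end{equation}

Let $S_j=\chi(2^{-j}D_{x''})$ and $\Delta_j=S_j-S_{j-1}$. If $d=n$, then $S_j$ is the identity. Let $K_0$ have symbol $a\chi(\theta)$, and for $k\ge1$ let $K_k$ have symbol $a_k=a\,(\chi(2^{-k}\theta)-\chi(2^{1-k}\theta))$. For Schwartz functions we have
\begin{equation}\label{eq:split}
\Lambda_K(f_1,f_2,f_3)=\sum_{k\ge0}\Lambda_{K_k}(f_1,f_2,S_{k+k_1}f_3)+\sum_{j>k_1}\Lambda_{K^j}(f_1,f_2,\Delta_jf_3),
\end{equation}
where $K^j$ has symbol $a\chi(2^{k_1+1-j}\theta)$. We call the two sums the low and the high frequency parts.

\section{The low frequency case}\label{sec:low}

We start with a discrete model in which the three wave packets sit at different points, related by bi-Lipschitz maps. The proof is the tree selection argument of Lacey and Thiele; see \cite{LT1,T}, and \cite{PT} for higher dimensions. We give it in order to show that these maps do no harm.

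In this lemma $|\cdot|$ is the maximum norm. Given $\epsilon>0$, a \emph{tile} $P$ consists of a dyadic cube $I_P$, with side $\ell_P$ and centre $u_P$, and a frequency $\omega_P\in\epsilon\ell_P^{-1}\Z^n$.

\begin{lem}\label{lem:model}
Let $A\ge10\epsilon$, and let $b_1,b_2,b_3\in\R^n$ satisfy $|b_i|\le A$ and $|b_i-b_j|\ge20\epsilon$ for $i\ne j$. Let $\kappa_1,\kappa_2,\kappa_3$ be bi-Lipschitz maps of $\R^n$, and put $\omega^i_P=\omega_P+b_i/\ell_P$. Suppose that $\psi_P^i$ has spectrum in $\{|\xi-\omega_P^i|\le\epsilon/\ell_P\}$ and that
\[
|\psi_P^i(x)|\le\ell_P^{-n/2}\big(1+|x-\kappa_i(u_P)|/\ell_P\big)^{-n-2}.
\]
Then $\sum_P|I_P|^{-1/2}\prod_{i=1}^3|\langle f_i,\psi_P^i\rangle|\lesssim\nf$.
\end{lem}

\begin{proof}
We may sum over a finite set of tiles in which distinct side lengths have ratio at least $4A/\epsilon$. By \ref{T3}, applied after linearising with unimodular coefficients, we may assume that $|f_i|\le1_{E_i}$. Put $c^i_P=\langle f_i,\psi^i_P\rangle$. Since $\kappa_i$ is bi-Lipschitz,
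\begin{equation}\label{eq:inner}
|\langle\psi^i_P,\psi^i_{P'}\rangle|\lesssim(\ell_{P'}/\ell_P)^{n/2}\big(1+|u_P-u_{P'}|/\ell_P\big)^{-n-2}\qquad\text{if }\ell_{P'}\le\ell_P .
\end{equation}
Given a set $\mathbb P$ of tiles, a dyadic cube $I$, a point $\xi\in\R^n$ and $e\in\{\pm e_1,\dots,\pm e_n\}$, define
\begin{align*}
T=T(I,\xi)&=\{P\in\mathbb P: I_P\subset I,\ |\omega_P-\xi|\le2A/\ell_P\},\\
T^{i,e}&=\{P\in T: e\cdot(\omega_P^i-\xi)\ge10\epsilon/\ell_P\}.
\end{align*}
We call $T$ a tree and write $I_T=I$, $\xi_T=\xi$. A tree contains $O(1)$ tiles over each cube. Let $\size_i(\mathbb P)^2$ be the supremum of $|I_T|^{-1}\sum_{P\in T^{i,e}}|c_P^i|^2$ over all $T$ and $e$.

Every tile $P$ belongs to some $T^{i,e}$ with $I_T=I_P$, so $|c^i_P|\le\size_i(\mathbb P)|I_P|^{1/2}$. By the separation of the $b_i$, every tile of a tree $T$ lies in $\bigcup_eT^{i,e}$ for at least two values of $i$. The Cauchy--Schwarz inequality in those two indices gives
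\begin{equation}\label{eq:tree}
\sum_{P\in T}|I_P|^{-1/2}|c_P^1c_P^2c_P^3|\lesssim|I_T|\prod_i\size_i(\mathbb P).
\end{equation}

Next we show that $\size_i\lesssim1$. Packets of different scales in $T^{i,e}$ have disjoint spectra, so by \eqref{eq:inner} they obey Bessel's inequality up to a constant. We apply it to the restriction of $f_i$ to a ball of radius $C\ell(I_T)$ around $\kappa_i(I_T)$. The rest of $f_i$ contributes $O(|I_P|^{1/2}\ell_P/\ell(I_T))$ to $c_P^i$, and the squares of these numbers sum to $O(|I_T|)$.

We claim that if $\size_i(\mathbb P)\le2s$, then one can remove trees with $\sum|I_T|\lesssim s^{-2}\|f_i\|_2^2$ so that the remaining set has $\size_i\le s$. Treat the vectors $e$ one at a time. Among the trees with $\sum_{T^{i,e}}|c_P^i|^2>s^2|I_T|$, choose one with $e\cdot\xi_T$ maximal, remove it from $\mathbb P$, and repeat as long as possible. The chosen trees have the following property:
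\begin{quote}
$(*)$ if $P\in T^{i,e}$, $P'\in T'^{\,i,e}$, $\ell_{P'}<\ell_P$ and $|\omega_P^i-\omega^i_{P'}|\le4\epsilon/\ell_{P'}$, then $I_{P'}\cap I_T=\emptyset$.
\end{quote}
Indeed, $|\xi_T-\omega^i_{P'}|\le5\epsilon/\ell_{P'}$. Thus $e\cdot\xi_T>e\cdot\xi_{T'}$, so $T$ was chosen before $T'$, and $P'$ would have been removed with $T$ if $I_{P'}\subset I_T$.

Let $S=\sum|c_P^i|^2$, summed over all the chosen sets $T^{i,e}$. Then $s^2\sum|I_T|\le S\le\|f_i\|_2\|\sum c_P^i\psi_P^i\|_2$. Expand the square of the last norm. Pairs of equal scale contribute $O(S)$ by \eqref{eq:inner}. For fixed $P\in T^{i,e}$, consider the smaller tiles $P'$ with $\langle\psi^i_P,\psi^i_{P'}\rangle\ne0$. By $(*)$, applied to $P,P'$ and also to pairs of such $P'$, the cubes $I_{P'}$ lie outside $I_T$ and have bounded overlap. Hence pairs of different scales contribute at most a constant times
\[
s^2\sum_T\sum_{P\in T}\int_{\R^n\setminus I_T}\big(1+|x-u_P|/\ell_P\big)^{-n-2}\dd x\lesssim s^2\sum_T|I_T|\le S .
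\]
So $S\lesssim\|f_i\|_2^2$, which proves the claim.

Put $s_i=|E_i|^{-1/2}$. Iterating the claim, we split the tiles that contribute to the sum into sets $\mathbb P_\lambda$, $\lambda\in2^\Z$. Each $\mathbb P_\lambda$ is a union of trees with $\sum|I_T|\lesssim\lambda^{-2}$, and $\size_i(\mathbb P_\lambda)\lesssim\min(\lambda/s_i,1)$. If, say, $s_1\le s_2\le s_3$, then \eqref{eq:tree} bounds the full sum by a constant times
\[
\sum_\lambda\lambda^{-2}\prod_i\min(\lambda/s_i,1)\lesssim\frac{s_1(1+\log(s_2/s_1))}{s_1s_2s_3}\lesssim\prod_is_i^{-2/p_i}=\prod_i|E_i|^{1/p_i}.
\]
The last inequality holds because the numbers $1-2/p_i$ are positive and add up to $1$.
\end{proof}

\begin{thm}\label{thm:low}
The low frequency part of \eqref{eq:split} is $O(\nf)$, uniformly for admissible $\Gamma$ and for $K$ in a bounded family. In particular, if $\phi(x,y)=x+y$, then $|\Lambda_K|\lesssim\nf$ with the same uniformity.
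\end{thm}

\begin{proof}
The second assertion is the case $d=n$ of the first. The term $k=0$ is covered by \eqref{eq:trivial}. Let $k\ge1$ and $\ell=2^{-k}$, and let $u$ run over the centres of the dyadic cubes of side $\ell$. Put $z_u=(u,\Gamma(u))$. Choose a Schwartz function $\varrho$ with $\int\varrho=1$ and spectrum in $\{|\xi|\le\epsilon_0\}$, so that $\sum_u\varrho((x-u)/\ell)=1$. Insert this partition in $\Lambda_{K_k}$. In the term indexed by $u$, replace $a_k(x,\theta)$ by $a_k(u,\theta)$, and replace $\Gamma$ and $\phi$ by their linearisations at $u$ and $z_u$.

To estimate the error, note that H\"older's inequality and \eqref{eq:bilip} give
\[
\sum_u\iint|f_1(x)f_2(y)f_3(\phi_u(z))|\,\ell^{-n}\big(1+|z-z_u|/\ell\big)^{-3n}\dd z\lesssim\nf
\]
for any maps $\phi_u$ with $\phi_u(z_u)=\phi(z_u)$ and $\|D\phi_u-(I,I)\|\le\epsilon_0$. The replacements of $a_k$ and $\Gamma$ change the kernel by at most $C\ell$ times the weight in this formula. The difference between $\phi$ and its linearisation lies in $W$ and is $O(|z-z_u|^2)$, while $\|\nabla_{x''}S_{k+k_1}f_3\|_{p_3}\lesssim\ell^{-1}\|f_3\|_{p_3}$. By the fundamental theorem of calculus, the total error at scale $k$ is therefore $O(2^{-k}\nf)$, which is summable.

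After the replacements, the term indexed by $(k,u)$ equals
\[
\ell^n\iiint\mathfrak m\;\widehat f_1(\xi_1)e^{iu\cdot\xi_1}\,\widehat f_2(\xi_2)e^{i\Gamma(u)\cdot\xi_2}\,\widehat f_3(\xi_3)e^{i\phi(z_u)\cdot\xi_3}\db\xi_1\db\xi_2\db\xi_3,
\]
where, with $\theta=\xi_2+\partial_y\phi(z_u)^T\xi_3$,
\[
\mathfrak m=\chi(2^{-k_1}\ell\xi_3'')\,a_k(u,\theta)\,\widehat\varrho\big(-\ell(\xi_1+\partial_x\phi(z_u)^T\xi_3+\Gamma'(u)^T\theta)\big).
\]
The derivatives of $\mathfrak m$ of order $\nu$ are $O(\ell^\nu)$. The vector $DR^T\xi_3$ depends only on $\xi_3''$. So on the support of $\mathfrak m$ we have $\frac12\le\ell|\theta|\le2$ and
\[
\xi_2+\xi_3=\theta+O(2^{k_1}\epsilon_0/\ell),\qquad\xi_1+\xi_3=-L^T\theta+O(2^{k_1}\epsilon_0/\ell).
\]
Since $L$ and $I+L$ are invertible and $\epsilon_0$ is small, the mutual distances of $\xi_1$, $\xi_2$ and $-\xi_3$ are all comparable to $1/\ell$.

Localise each of $\xi_1,\xi_2,-\xi_3$ by a smooth partition of unity to cubes of side $\frac32\epsilon/\ell$ centred at the points of $\epsilon\ell^{-1}\Z^n$. For small $\epsilon$, the non-zero pieces are centred at triples $(\omega+b_i/\ell)_{i=1}^3$, where $b_3=0$ and $(b_1,b_2)$ ranges over a fixed finite set satisfying the hypotheses of Lemma \ref{lem:model}. Expand each piece in a Fourier series on the concentric cube of side $2\epsilon/\ell$, multiplied by a tensor product of cut-off functions. The coefficients decay rapidly, uniformly in $k,u,\omega$, while the constants in the size estimates for the resulting packets grow polynomially in the Fourier index. We thus obtain a rapidly convergent series of sums as in Lemma \ref{lem:model}, for the functions $f_1,f_2,\overline{f_3}$ and the maps $\kappa_1(u)=u$, $\kappa_2=\Gamma$, $\kappa_3(u)=\phi(z_u)$. That lemma completes the proof.
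\end{proof}

\section{The high frequency case}\label{sec:high}

From now on $d<n$. Let $\PP$ be the space of real polynomials in $(x,y)$ of degree at most $N$. Let $\PP_0$ consist of those of the form $\Phi_1(x)+\Phi_2(y)+\Phi_3(x+y)$, and $\PP_1$ of those with $\Phi(x,0)=\Phi(0,y)=\Phi(x,x)=0$. Both subspaces are graded, and
\begin{equation}\label{eq:direct}
\PP=\PP_0\oplus\PP_1 .
\end{equation}
Indeed, affine functions lie in $\PP_0$. A homogeneous $\Phi$ of degree $\nu\ge2$ is brought into $\PP_1$ by subtracting first $\Phi(x,0)+\Phi(0,y)$, and then $c(x+y)-c(x)-c(y)$ with the unique $c$ that corrects the diagonal. This $c$ exists because $2^\nu\neq2$, and the same fact shows that the sum is direct.

Fix a basis $\Theta=(\Theta_1,\dots,\Theta_m)$ of $\PP_1$ consisting of homogeneous polynomials, of degrees $2\le d_i\le N$. Fix also $M=2n+m+2$ and a large radius $r_0$ depending on $L$ and $n$. By an \emph{amplitude} we shall now mean a smooth function $\Psi$ supported in $\{|z|\le r_0\}$.

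\subsection{Charts}

\begin{lem}\label{lem:charts}
If $\rho_1$ is small, then for each $z_0=(x_0,y_0)$ with $|z_0|\le\rho_1$ there are diffeomorphisms $X,Y,Z$ of $\R^n$, taking $x_0,y_0,\phi(z_0)$ to $0$, with the following properties. Their derivatives are bounded uniformly in $z_0$, their differentials tend uniformly to $I$ as $z_0\to0$, and their first $d$ components are those of translations. Moreover
\[
Z\circ\phi\,(X^{-1}x,Y^{-1}y)=x+y+\mathsf A\,\Theta(x,y)+O(|z|^{N+1}),
\]
where the remainder takes values in $W$, and $\mathsf A\colon\R^m\to W$ is a linear map with $|\mathsf A^T\zeta|\approx|\zeta''|$.
\end{lem}

\begin{proof}
Use first the coordinates $\phi(x,y_0)-\phi(z_0)$, $\phi(x_0,y)-\phi(z_0)$ and $w-\phi(z_0)$. In them $\phi(x,0)=x$ and $\phi(0,y)=y$. There is a unique polynomial map $G$ of degree at most $N$, tangent to the identity at $0$, with $G(\phi(x,x))=2G(x)+O(|x|^{N+1})$. Its homogeneous parts are found recursively, dividing by $2^\nu-2$ at degree $\nu$. Hence $G$ depends continuously on $z_0$, its first $d$ components are $x'$, and it is the identity when $z_0=0$.

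Multiply $G-\mathrm{id}$ by $\chi$ and compose the three coordinates with the resulting map. The components of the Taylor polynomial of order $N$ of $\phi-x-y$ now belong to $\PP_1$, and this defines $\mathsf A$. The bound $|\mathsf A^T\zeta|\gtrsim|\zeta''|$ holds for $z_0=0$ by Lemma \ref{lem:normal}(iii), and for small $z_0$ by continuity.
\end{proof}

We fix $\rho_1$ so small that all the maps $Y\circ\Gamma\circ X^{-1}$ are admissible, and then take $\rho_0$ much smaller than $\rho_1$. A \emph{box} is a pair $Q=(z_0,\tau)$ with $\tau>0$ small and $|z_0|+\sqrt\tau\le\rho_1$. Its \emph{chart} consists of the maps $X_Q=X/\tau$, $Y_Q=Y/\tau$ and $Z_Q=Z/\tau$. Put $\E=\E_Q=\mathsf A\operatorname{diag}(\tau^{d_i-1})$. Then
\begin{equation}\label{eq:E}
\tau^{N-1}|\zeta''|\lesssim|\E^T\zeta|\lesssim\tau|\zeta''| ,
\end{equation}
so $\E\colon\R^m\to W$ has a right inverse of norm $O(\tau^{1-N})$. In the chart, the Taylor remainder is $O(\tau^N)$ and lies in $W$. Therefore $\phi$ becomes
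\begin{equation}\label{eq:phiQ}
\phi_Q(x,y)=x+y+\E\big(\Theta(x,y)+\tau\Upsilon_Q(x,y)\big),
\end{equation}
where $\Upsilon_Q=O(|z|^{N+1})$ is bounded in $C^\infty$ on bounded sets, uniformly in $Q$.

For an amplitude $\Psi$ and $\Phi\in\PP$ we define
\begin{align*}
\Lambda^Q_\Psi(f_1,f_2,f_3)&=\iint f_1(x)f_2(y)f_3(\phi_Q(x,y))\,\Psi(x,y)\dd x\dd y,\\
\Lambda^{\Phi}_\Psi(f_1,f_2,f_3)&=\iint f_1(x)f_2(y)f_3(x+y)\,e^{i\Phi(x,y)}\,\Psi(x,y)\dd x\dd y .
\end{align*}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:L2}
|\Lambda^Q_\Psi(f_1,f_2,f_3)|\lesssim\|\Psi\|_\infty\textstyle\prod_i\|f_i\|_2 .
\end{equation}
We transport functions to the chart by $f_1^Q=\chi(\cdot/4r_0)\,f_1\circ X_Q^{-1}$, and define $f_2^Q$, $f_3^Q$ in the same way with $Y_Q$, $Z_Q$.

The quantity $|\E^T\zeta|$ measures how far the frequency $\zeta$ is from being a modulation symmetry on $Q$. The next theorem says that the frequencies with $|\E^T\zeta|\ge\tau^{-1/2}$ are negligible. Put $\langle\cdot\rangle=(1+|\cdot|^2)^{1/2}$ and
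\[
\|f\|_Q=\|f\|_2+\tau^{-1/2}\|\langle\E^TD\rangle^{-1}f\|_2 .
\]

\begin{thm}\label{thm:smooth}
There is $c\in(0,\frac18]$ such that, for every box $Q=(z_0,\tau)$ and every amplitude $\Psi$,
\[
|\Lambda^Q_\Psi(f_1,f_2,f_3)|\lesssim\tau^c\,\|\Psi\|_{C^M}\|f_1\|_2\|f_2\|_2\|f_3\|_Q .
\]
\end{thm}

The proof is given in Section \ref{sec:smooth}. It uses Lemmas \ref{lem:osc} and \ref{lem:freeze} below.

\subsection{Polynomial phases}

The first case in the following proof is the Cauchy--Schwarz argument of \cite{CLTT}. The second case does not occur when $n=1$.

\begin{lem}\label{lem:osc}
There is $c_0>0$ such that $|\Lambda^\Phi_\Psi(f_1,f_2,f_3)|\lesssim(1+\|\Phi\|)^{-c_0}\|\Psi\|_{C^M}\prod_i\|f_i\|_2$ for all $\Phi\in\PP_1$.
\end{lem}

\begin{proof}
We may assume that $\lambda=\|\Phi\|$ is large, that $f_1,f_2$ are supported in the ball $B$ of radius $r_0$, and that $f_3$ is supported in $2B$. By Fourier inversion, any amplitude can be removed at the cost of its $C^{2n+1}$ norm. Write $\Phi=x\cdot\mathsf Sy+\Phi^*$, where $\mathsf S$ is antisymmetric and $\Phi^*\in\PP_1$ contains the terms of degree at least three.

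Suppose first that $\|\Phi^*\|\ge\lambda^{1/(8n+4)}$. We claim that the polynomials
\[
U_{ijk}=\partial_{x_i}\partial_{y_j}(\partial_{x_k}-\partial_{y_k})\Phi^*
\]
satisfy $\max\|U_{ijk}\|\gtrsim\|\Phi^*\|$. It is enough to show that a homogeneous $\Phi^*$ for which they all vanish is zero. In that case $\partial_{x_i}\partial_{y_j}\Phi^*=F_{ij}(x+y)$, and $\partial_kF_{ij}=\partial_iF_{kj}=\partial_jF_{ik}$. So $\partial_kF_{ij}$ is symmetric in all three indices. As $F_{ij}$ is homogeneous of positive degree, Euler's identity gives $F_{ij}=F_{ji}$. Hence $F_{ij}=\partial_i\partial_jF$ for a polynomial $F$. Then $\Phi^*-F(x+y)$ has no mixed derivatives, so $\Phi^*\in\PP_0\cap\PP_1=\{0\}$.

Now remove the amplitude, assume that $|f_i|\le1$, and put $\Phi_s(x,y)=\Phi(x+s,y-s)-\Phi(x,y)$. Three applications of the Cauchy--Schwarz inequality, which remove $f_3$, $f_2$ and $f_1$ in turn, bound the eighth power of the form by a constant times
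\[
\int_{2B}\int_{B^4}e^{i[\Phi_s(x,y)-\Phi_s(\bar x,y)-\Phi_s(x,\bar y)+\Phi_s(\bar x,\bar y)]}\dd x\dd\bar x\dd y\dd\bar y\dd s .
\]
The derivative $\partial_{s_k}\partial_{x_i}\partial_{y_j}$ of this phase at $s=0$ is $U_{ijk}$. By \ref{T1} the integral is $O(\|\Phi^*\|^{-1/N})$. Interpolation with Young's inequality on $L^{3/2}\times L^{3/2}\times L^{3/2}$ gives the required decay on $L^2$.

Suppose next that $\|\Phi^*\|<\lambda^{1/(8n+4)}$. Then $\|\mathsf S\|\approx\lambda$, and $\Psi e^{i\Phi^*}$ can be removed at the cost $O(\lambda^{1/4}\|\Psi\|_{C^M})$. After a rotation, $x\cdot\mathsf Sy$ is the sum of $b(x_1y_2-x_2y_1)$, with $|b|\approx\lambda$, and a function of the other variables. Apply \ref{T2} in the first two variables and the Cauchy--Schwarz inequality in the others. This gains $\lambda^{-1/2}$.
\end{proof}

We next add a polynomial phase to Theorem \ref{thm:low}. The scheme is that of F.~Ricci and Stein \cite{RiS}, used in \cite{CLTT} for $n=1$ and linear $\Gamma$.

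\begin{prop}\label{prop:poly}
Let $\Gamma$ be admissible and let $\Psi(x,y)=K(x,y-\Gamma(x))$ be an amplitude, where $K$ belongs to a bounded family of standard kernels. Then $|\Lambda_\Psi^\Phi(f_1,f_2,f_3)|\lesssim\nf$, uniformly in $\Gamma$, $K$ and $\Phi\in\PP$.
\end{prop}

\begin{proof}
By \ref{K1} and \eqref{eq:trivial} we may replace $K$ by $K\chi(t)$. For a dyadic cube $I$ with side $\ell_I\le1$ and centre $u_I$, let $z_I=(u_I,\Gamma(u_I))$, and let $\lambda_I$ be the norm of the $\PP_1$-component of $\Phi(z_I+\ell_I\,\cdot)$. The space $\PP_0$ contains the affine functions and is invariant under translations and dilations. Hence
\begin{equation}\label{eq:lam}
\lambda_I\lesssim(\ell_I/\ell_{I'})^2\lambda_{I'}\qquad\text{if }\ell_I\le\ell_{I'}\text{ and }|u_I-u_{I'}|\lesssim\ell_{I'} .
\end{equation}
The maximal cubes $J$ with $\lambda_J\le1$ therefore partition $\R^n$. By \eqref{eq:lam}, two of them whose dilates by a fixed factor meet have comparable sides, so these dilates have bounded overlap. Let $\mathcal I$ be the set of cubes of side at most $1$ that strictly contain some $J$. Then $\lambda_I>1$ for $I\in\mathcal I$, and \eqref{eq:lam} gives $\sum_{I\in\mathcal I}\lambda_I^{-c_0}1_I\lesssim1$. We have
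\[
K\chi(t)=\sum_J1_J(x)K\chi(t/\ell_J)+\sum_{I\in\mathcal I}1_I(x)K\big(\chi(t/\ell_I)-\chi(2t/\ell_I)\big).
\]
Rescale each term to unit size about $z_J$ or $z_I$. Absorb the characteristic function into $f_1$, keeping a smooth cut-off in its place, and absorb the $\PP_0$-component of the phase into $f_1,f_2,f_3$.

For $J$, the remaining exponential is bounded in $C^\infty$. By \ref{K2}, \ref{K3} and Theorem \ref{thm:low}, this term is bounded by the product of the $L^{p_i}$ norms of the $f_i$ over balls of radius $C\ell_J$ centred at $u_J$, $\Gamma(u_J)$ and $u_J+\Gamma(u_J)$. These products are summed by H\"older's inequality and the bounded overlap.

For $I\in\mathcal I$ we apply Lemma \ref{lem:osc}. Let $M_2f=(M|f|^2)^{1/2}$, where $M$ is here the Hardy--Littlewood maximal operator. The sum over $\mathcal I$ is at most a constant times
\[
\int\sum_{I\in\mathcal I}\lambda_I^{-c_0}1_I(x)\,M_2f_1(x)\,M_2f_2(\Gamma(x))\,M_2f_3(x+\Gamma(x))\dd x\lesssim\nf ,
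\]
since each $p_i>2$.
\end{proof}

\subsection{Freezing the frequency}

Fix a real Schwartz function $\vartheta$ on $\R^m$, with spectrum in the unit ball, such that $\vartheta(\Theta(z))\ge1$ for $|z|\le2r_0$. Given a box and $\omega\in\R^m$, put
\[
f_{i,\omega}=\chi\big(\tfrac12(\omega+\E^TD)\big)f_i\quad(i=1,2),\qquad f_{3,\omega}=(2\pi)^{-m}\,\widehat\vartheta(\omega-\E^TD)f_3 .
\]
Each of these functions is an average of translates of $f_i$ against a measure of bounded mass. Together with Plancherel's theorem and interpolation, this gives
\begin{equation}\label{eq:orth}
\sup_\omega\|f_{i,\omega}\|_s+\Big(\int\|f_{i,\omega}\|_s^s\dd\omega\Big)^{1/s}\lesssim\|f_i\|_s,\qquad2\le s<\infty .
\end{equation}

\begin{lem}\label{lem:freeze}
Suppose that $f_3$ has spectrum in $\{|\E^T\zeta|\le2\tau^{-1/2}\}$, and put $\widetilde\Psi=\Psi/\vartheta(\Theta)$. Then
\[
\Lambda_\Psi^Q(f_1,f_2,f_3)=\int\Lambda^{\omega\cdot\Theta}_{\widetilde\Psi}(f_{1,\omega},f_{2,\omega},f_{3,\omega})\dd\omega+O\Big(\tau^{1/2}\|\Psi\|_{C^M}\textstyle\prod_i\|f_i\|_2\Big).
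\]
\end{lem}

\begin{proof}
We have $\|\E^T\nabla f_3\|_2\lesssim\tau^{-1/2}\|f_3\|_2$. By the fundamental theorem of calculus and the argument for \eqref{eq:L2}, dropping $\tau\Upsilon_Q$ from \eqref{eq:phiQ} produces an acceptable error. Fourier inversion gives
\[
\vartheta(v)f_3(w+\E v)=\int f_{3,\omega}(w)e^{i\omega\cdot v}\dd\omega ,
\]
and $f_{3,\omega}=0$ unless $|\omega|\le3\tau^{-1/2}$. Taking $w=x+y$ and $v=\Theta(x,y)$, we obtain the stated formula with $f_1,f_2$ in place of $f_{1,\omega},f_{2,\omega}$.

Let $V=\widetilde\Psi e^{i\omega\cdot\Theta}$, and let $V_0$ be the part of $V$ with spectrum in the ball of radius $1/\|\E\|\gtrsim1/\tau$. In $\iint f_1(x)f_2(y)f_{3,\omega}(x+y)V_0$, only frequencies with $|\xi_i+\xi_3|\le1/\|\E\|$ and $|\omega-\E^T\xi_3|\le1$ occur. They satisfy $|\omega+\E^T\xi_i|\le2$, so $f_i$ may be replaced by $f_{i,\omega}$ there, for $i=1,2$. By the Cauchy--Schwarz and Sobolev inequalities, the form with $V-V_0$ in place of $V_0$ has norm on $L^2\times L^2\times L^2$ at most a constant times
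\[
\|V-V_0\|_{H^n}\lesssim\tau^{M-n}\|V\|_{H^M}\lesssim\tau^{M/2-n}\|\Psi\|_{C^M}.
\]
Integration in $\omega$ costs $\tau^{-m/2}$, and $M/2-n-m/2=1$.
\end{proof}

\subsection{Boundedness of the high frequency part}

The kernel $K^j$ is the convolution in $t$ of $K$ with a Schwartz function at scale $2^{-j}$. So $|K^j|\lesssim2^{-j}|t|^{-n-1}$ for $|t|\ge2\rho_0$. By \eqref{eq:trivial} we may replace $K^j$ in \eqref{eq:split} by $K^j\chi(t/2\rho_0)$, and we keep the notation $K^j$.

Put $\widetilde\Delta_j=S_{j+3}-S_{j-4}$. We claim that
\begin{equation}\label{eq:match}
|\Lambda_{K^j}((1-\widetilde\Delta_j)f_1,f_2,\Delta_jf_3)|+|\Lambda_{K^j}(f_1,(1-\widetilde\Delta_j)f_2,\Delta_jf_3)|\lesssim2^{-j}\nf .
\end{equation}
The first form is the integral of $f_1(x',\bar x)f_2(y)f_3(x'+y',w)$, where $\bar x,w\in\R^{n-d}$, against a kernel which has compact support in $(x',y)$. This kernel is an oscillatory integral in $(x'',\xi,\zeta,\theta)$ with phase
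\[
\xi\cdot(x''-\bar x)+\zeta\cdot(\phi(x,y)''-w)-\theta\cdot(y-\Gamma(x)).
\]
On the support of its amplitude, $2^{j-1}\le|\zeta|\le2^{j+1}$ and $|\theta|\le2^{j-k_1}$, and either $|\xi|\le2^{j-3}$ or $|\xi|\ge2^{j+3}$. By the choice of $k_1$ and $\epsilon_0$, the $x''$-gradient of the phase has size $\gtrsim|\xi|+2^j$. Integration by parts in $x''$, $\xi$ and $\zeta$ shows that the kernel is $O(2^{-j}\langle\bar x\rangle^{-n-1}\langle w\rangle^{-n-1})$, and H\"older's inequality gives the bound. The second form is treated in the same way, using $y''$.

Interpolation between $L^2$ and $L^\infty$ gives $\sum_j\|\widetilde\Delta_jf_i\|_{p_i}^{p_i}\lesssim\|f_i\|_{p_i}^{p_i}$. Also $\Delta_j=\Delta_j\widetilde\Delta_j$. In view of \eqref{eq:match} and H\"older's inequality in $j$, Theorem \ref{main} now follows from Theorem \ref{thm:low} and the next proposition.

\begin{prop}
We have $|\Lambda_{K^j}(f_1,f_2,\Delta_jf_3)|\lesssim\nf$, uniformly in $j$.
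\end{prop}

\begin{proof}
By \eqref{eq:trivial} we may assume that $j$ is large. With $c$ as in Theorem \ref{thm:smooth}, put
\[
\delta=\frac c{n+M},\qquad\tau_0=2^{-j/(N+1)},\qquad\tau_{l+1}=\tau_l^{1+\delta}.
\]
Let $l_*$ be the least index with $\tau_{l_*}^{1+\delta}\le2^{-j}$. It does not depend on $j$. Split $K^j$ into the \emph{outer part} $K^j(1-\chi(t/\tau_0))$ and the \emph{blocks}
\[
K^j\big(\chi(t/\tau_l)-\chi(t/\tau_{l+1})\big)\quad(0\le l<l_*),\qquad K^j\chi(t/\tau_{l_*}).
\]
It suffices to estimate each of these pieces.

\medskip\noindent\textbf{Case I: the blocks.}
The block with $\tau=\tau_l$ is supported in $|t|\le2\tau$, and its derivatives of order $\nu$ are $O(\tau^{-(1+\delta)(n+\nu)})$. This follows from \ref{K1} if $l<l_*$, and from the support of the symbol of $K^j$ if $l=l_*$. Decompose the block by a smooth partition of unity in $x$ at scale $\tau$, indexed by $u\in\tau\Z^n$, and let $Q=((u,\Gamma(u)),\tau)$. In the chart of $Q$, the corresponding piece of the form is
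\[
\tau^n\Lambda_\Psi^Q(f_1^Q,f_2^Q,h^Q),\qquad\text{where } h=\Delta_jf_3\text{ and }\|\Psi\|_{C^M}\lesssim\tau^{-\delta(n+M)}=\tau^{-c}.
\]
By \ref{K2} and \ref{K3}, both $\Psi$ and $\widetilde\Psi$ satisfy the hypotheses of Proposition \ref{prop:poly} uniformly, for the admissible map $Y_Q\circ\Gamma\circ X_Q^{-1}$.

Write $h^Q=h_0+h_1$ with $h_0=\chi(\tau^{1/2}\E^TD)h^Q$. Since $\|h_1\|_Q\lesssim\|h^Q\|_2$, Theorem \ref{thm:smooth} applies to $h_1$, and its gain cancels the factor $\tau^{-c}$. To $h_0$ we apply Lemma \ref{lem:freeze}, then Proposition \ref{prop:poly} for each $\omega$, and then H\"older's inequality in $\omega$ with \eqref{eq:orth}. The transported functions are supported in a fixed ball, so their $L^2$ norms are controlled by their $L^{p_i}$ norms. We obtain
\[
|\Lambda_\Psi^Q(f_1^Q,f_2^Q,h^Q)|\lesssim\|f_1^Q\|_{p_1}\|f_2^Q\|_{p_2}\|h^Q\|_{p_3}.
\]
Finally, $\sum_u\tau^n\|f_1^Q\|_{p_1}^{p_1}\lesssim\|f_1\|_{p_1}^{p_1}$, and likewise for $f_2$ and $h$. H\"older's inequality in $u$ completes this case.

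\medskip\noindent\textbf{Case II: the outer part.}
Let $\tau=\tau_0$, and use a smooth partition of unity in $(x,y)$ at scale $\tau$, indexed by $z_0\in\tau\Z^{2n}$. With $Q=(z_0,\tau)$, the corresponding piece is $\tau^n\Lambda_\Psi^Q(f_1^Q,f_2^Q,(\Delta_jf_3)^Q)$, and by \ref{K1}
\[
\|\Psi\|_{C^M}\lesssim\mu_Q:=\big(1+|y_0-\Gamma(x_0)|/\tau\big)^{-n}.
\]
We can write $\Delta_jf_3=2^{-j}\sum_{i>d}\partial_iH_i$ with $\|H_i\|_{p_3}\lesssim\|f_3\|_{p_3}$. Put $H=|\Delta_jf_3|+\sum|H_i|$.

The map $Z$ takes vector fields with values in $W$ to fields of the same kind. By \eqref{eq:E}, in the chart the field $2^{-j}\partial_i$ is therefore a combination of the constant fields $\E e_k\cdot\nabla$, $1\le k\le m$, with coefficients whose $C^1$ norms are $O(2^{-j}\tau^{-1}\tau^{1-N})=O(\tau)$. Moving the coefficients and the cut-off function inside the derivatives, we find that $\|(\Delta_jf_3)^Q\|_Q$ is bounded by a constant times the $L^2$ average of $H$ over the ball $B(\phi(z_0),C\tau)$.

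By \eqref{eq:bilip}, the sum of $\mu_Q$ over the boxes for which one of $x_0$, $y_0$, $\phi(z_0)$ lies within $C\tau$ of a given point is $O(\log(1/\tau))$. Theorem \ref{thm:smooth} and H\"older's inequality with the weights $\mu_Q$ now bound the outer part by $C\tau^c\log(1/\tau)\nf$.
\end{proof}

\section{A counterexample in the smooth category}\label{sec:counter}

As for the Hilbert transform along flat curves \cite{NW}, smoothness alone is not enough.

\begin{prop}
For every $n\ge1$ there are a compactly supported standard kernel and a non-degenerate $C^\infty$ pair such that \eqref{eq:T} is not bounded from $L^p\times L^q$ to $L^r$ for any $p,q,r$.
\end{prop}

\begin{proof}
Let $G(s)=e^{-1/s}$ for $s>0$ and $G(s)=0$ otherwise. For a small $\rho>0$, take
\[
\gamma_1=x+t,\qquad\gamma_2=x-t+G(t_1)e_1,\qquad K=\chi(x)\chi(t/\rho)\,\mathrm{p.v.}\,\frac{t_1}{|t|^{n+1}} .
\]
The functions $f_\lambda(x)=e^{i\lambda x_1}\chi(x/10)$ have norms independent of $\lambda$. Since $K$ is odd in $t$, for $|x|\le1$ and $s>0$ we have
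\[
|T(f_\lambda,f_\lambda)(x)|=\Big|\int(e^{i\lambda G(t_1)}-1)K(x,t)\dd t\Big|\ge\int_{t_1>s}(1-\cos\lambda G(t_1))\,\chi(t/\rho)\frac{t_1\dd t}{|t|^{n+1}} .
\]
By the Riemann--Lebesgue lemma, the right-hand side tends to $\int_{t_1>s}\chi(t/\rho)\,t_1|t|^{-n-1}\dd t$ as $\lambda\to\infty$. This is unbounded as $s\to0$.
\end{proof}

\section{A smoothing estimate}\label{sec:smooth}

In this section we prove Theorem \ref{thm:smooth}. Lemma \ref{lem:freeze} handles only the frequencies with $|\E^T\zeta|\lesssim\tau^{-1/2}$. Larger frequencies enter this range when the box is shrunk. The next lemma, which compares neighbouring charts, ensures that they do not jump over it.

\begin{lem}\label{lem:compare}
Let $|z_0|,|z_1|\le\rho_1$ and $|z_1-z_0|\lesssim\tau$. Let $\E_0,\E_1$ be the matrices of the charts of $Q_0=(z_0,\tau)$ and $Q_1=(z_1,\tau)$, and put $\widetilde Z=Z_{Q_1}\circ Z_{Q_0}^{-1}$. Then
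\[
D\widetilde Z(w)\,\E_0=\E_1\mathsf B(w),
\]
where the matrix function $\mathsf B$ is bounded in $C^1$ on bounded sets, uniformly in $z_0,z_1,\tau$.
\end{lem}

\begin{proof}
Define $\widetilde X$ and $\widetilde Y$ in the same way as $\widetilde Z$. The three maps are bounded at the origin, and their derivatives of order $\nu\ge1$ are $O(\tau^{\nu-1})$. Fix $\zeta\in W$, and put $F=\zeta\cdot\widetilde Z$ and $\beta=|\E_1^T\zeta|$. From $\widetilde Z\circ\phi_{Q_0}=\phi_{Q_1}(\widetilde X,\widetilde Y)$ and \eqref{eq:phiQ} we get
\[
F(\phi_{Q_0}(x,y))-\zeta\cdot\widetilde X(x)-\zeta\cdot\widetilde Y(y)=(\E_1^T\zeta)\cdot(\Theta+\tau\Upsilon_{Q_1})(\widetilde X(x),\widetilde Y(y)).
\]
The right-hand side is $O(\beta)$ in $C^N$ near the origin.

Let $F(0)+\zeta_0\cdot w+F^*(w)$ be the Taylor polynomial of order $N$ of $F$, where $F^*$ contains the terms of degree at least two. Take Taylor polynomials of order $N$ in the identity above. Since $\|\E_0\|\lesssim\tau$, we find that, modulo polynomials of the form $\Phi_1(x)+\Phi_2(y)$,
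\[
(\E_0^T\zeta_0)\cdot\Theta(x,y)+F^*(x+y)=O(\beta+\tau\|F^*\|).
\]
By \eqref{eq:direct}, the linear map $(\omega,F^*)\mapsto\omega\cdot\Theta+F^*(x+y)$ is injective modulo such polynomials. As $\tau$ is small, it follows that $|\E_0^T\zeta_0|+\|F^*\|\lesssim\beta$. The derivatives of $F$ of order $N+1$ are $O(\tau^N|\zeta|)$, which is $O(\beta)$ by \eqref{eq:E}. Hence $|\nabla^2F|\lesssim\beta$ on bounded sets, and on such sets
\begin{equation}\label{eq:dual}
\|\E_0^TD\widetilde Z^T\zeta\|_{C^1}=\|\E_0^T\nabla F\|_{C^1}\lesssim|\E_1^T\zeta| .
\end{equation}

The matrix $D\widetilde Z\,\E_0$ has range in $W$. Let $\E_1^+\colon W\to\R^m$ be the right inverse of $\E_1$ for which $\E_1^+\E_1$ is an orthogonal projection, and put $\mathsf B=\E_1^+D\widetilde Z\,\E_0$. For $v\in\R^m$, apply \eqref{eq:dual} with $\zeta=(\E_1^+)^Tv$. This gives $\|\mathsf B^Tv\|_{C^1}\lesssim|v|$.
\end{proof}

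\begin{proof}[Proof of Theorem \ref{thm:smooth}]
For $0<\varepsilon\le1$, let $\mathcal N_\varepsilon(\tau)$ be the least constant such that
\[
|\Lambda^Q_\Psi(f_1,f_2,f_3)|\le\mathcal N_\varepsilon(\tau)\,\|\Psi\|_{C^M}\|f_1\|_2\|f_2\|_2\big(\|f_3\|_Q+\varepsilon\|\nabla f_3\|_2\big)
\]
for all boxes of size $\tau$. It is finite by \eqref{eq:L2}. If the last factor equals $1$ and $\tau\le\varepsilon$, then
\[
\|f_3\|_2^2\le\|\langle\E^TD\rangle^{-1}f_3\|_2\,\|\langle\E^TD\rangle f_3\|_2\lesssim\tau^{1/2}.
\]
Consequently
\begin{equation}\label{eq:base}
\mathcal N_\varepsilon(\tau)\lesssim\tau^{1/4}\qquad\text{for }\tau\le\varepsilon .
\end{equation}
Let $\alpha=1/(16N)$ and $c=\min(1/8,c_0/4)$. We shall prove that
\begin{equation}\label{eq:rec}
\mathcal N_\varepsilon(\tau)\le C\tau^c+C\,\mathcal N_\varepsilon(\tau^{1+\alpha}),
\end{equation}
with $C$ independent of $\varepsilon$. Iterating \eqref{eq:rec} and using \eqref{eq:base} then gives
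\[
\mathcal N_\varepsilon(\tau)\le\sum_{l\ge0}C^{l+1}\tau^{c(1+\alpha)^l}\lesssim\tau^c .
\]
The theorem follows on letting $\varepsilon\to0$, first for $f_3\in H^1$ and then for all $f_3\in L^2$ by density.

To prove \eqref{eq:rec}, normalise so that $\|\Psi\|_{C^M}$, $\|f_1\|_2$, $\|f_2\|_2$ and $\|f_3\|_Q+\varepsilon\|\nabla f_3\|_2$ all equal $1$. The bound on $\|f_3\|_Q$ allows us to write
\begin{equation}\label{eq:rep}
f_3=\tau^{1/2}\Big(H_0+\sum_{i=1}^m(\E e_i\cdot\nabla)H_i\Big),\qquad\|H_i\|_2\le1 .
\end{equation}
Indeed, take $H_0=\tau^{-1/2}\langle\E^TD\rangle^{-2}f_3$ and $H_i=-(\E e_i\cdot\nabla)H_0$. Put $H=|f_3|+\varepsilon|\nabla f_3|+\sum_{i=0}^m|H_i|$, so that $\|H\|_2\lesssim1$.

Let $\rho=\tau^\alpha$ and $\tau'=\rho\tau$. Decompose $\Psi$ by a smooth partition of unity at scale $\rho$, indexed by points $\tilde z=(\tilde x,\tilde y)\in\rho\Z^{2n}$ in a bounded set. Let $z_1$ be the point whose coordinates in the chart of $Q$ are $\tilde z$. Then $|z_1-z_0|\lesssim\tau$, so $Q'=(z_1,\tau')$ is a box. Passing to its chart, we write the piece indexed by $\tilde z$ as
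\[
\rho^{2n}\Lambda^{Q'}_{\Psi'}(f_1',f_2',f_3'),\qquad\|\Psi'\|_{C^M}\lesssim1,
\]
where $f_3'=\chi(\cdot/4r_0)\,f_3\circ Z_Q\circ Z_{Q'}^{-1}$, and $f_1',f_2'$ are defined similarly. Let $A_1,A_2,A_3$ be the $L^2$ averages of $f_1,f_2,H$ over the balls of radius $C\rho$ centred at $\tilde x$, $\tilde y$, $\phi_Q(\tilde z)$. Then
\[
\|f_1'\|_2\lesssim A_1,\qquad\|f_2'\|_2\lesssim A_2,\qquad\|f_3'\|_2+\varepsilon\|\nabla f_3'\|_2\lesssim A_3 .
\]

The chart of $Q'$ is obtained from that of $(z_1,\tau)$ by dilating by $1/\rho$. Its matrix $\E'$ satisfies $\rho^{-1}\E_1=\E'\operatorname{diag}(\rho^{-d_i})$, in the notation of Lemma \ref{lem:compare}. By that lemma, each field $\E e_i\cdot\nabla$ becomes a combination of the fields $\E'e_k\cdot\nabla$, with coefficients whose $C^1$ norms are $O(\rho^{-N})$. Moving these coefficients and the cut-off function inside the derivatives in \eqref{eq:rep}, we obtain
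\begin{equation}\label{eq:neg}
\|\langle\E'^TD\rangle^{-1}f_3'\|_2\lesssim\tau^{1/2}\rho^{-N}A_3=\tau^{7/16}A_3 .
\end{equation}
Now split $f_3'=g_1+g_2+g_3$ by sharp Fourier projections to the regions
\[
|\E'^T\zeta|\le\tau'^{-1/4},\qquad\tau'^{-1/4}<|\E'^T\zeta|\le\tau'^{-1/2},\qquad|\E'^T\zeta|>\tau'^{-1/2}.
\]

By \eqref{eq:neg} we have $\|g_1\|_2\lesssim\tau'^{-1/4}\tau^{7/16}A_3\le\tau^{1/8}A_3$. So by \eqref{eq:L2}, $g_1$ contributes $O(\tau^{1/8}A_1A_2A_3)$ to $\Lambda^{Q'}_{\Psi'}$.

To $g_2$ we apply Lemma \ref{lem:freeze} on $Q'$. Only values $|\omega|\gtrsim\tau'^{-1/4}$ occur, so Lemma \ref{lem:osc} gains $\tau'^{c_0/4}$ for each of them. We integrate in $\omega$ using the Cauchy--Schwarz inequality and \eqref{eq:orth} with $s=2$. The contribution of $g_2$ is $O(\tau^cA_1A_2A_3)$.

Finally, $\|g_3\|_{Q'}+\varepsilon\|\nabla g_3\|_2\lesssim A_3$, so $g_3$ contributes $O(\mathcal N_\varepsilon(\tau')A_1A_2A_3)$.

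It remains to sum over $\tilde z$. The average $A_1$ depends only on $\tilde x$, and $A_2$ only on $\tilde y$. For fixed $\tilde x$, the map $\tilde y\mapsto\phi_Q(\tilde z)$ is bi-Lipschitz. Hence
\[
\sum_{\tilde z}\rho^{2n}A_1A_2A_3\le\Big(\sum_{\tilde z}\rho^{2n}A_1^2A_2^2\Big)^{1/2}\Big(\sum_{\tilde z}\rho^{2n}A_3^2\Big)^{1/2}\lesssim\|f_1\|_2\|f_2\|_2\|H\|_2\lesssim1 .
\]
This proves \eqref{eq:rec}, and completes the proofs of Theorems \ref{thm:smooth} and \ref{main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} M.~A. Akivis and A.~M. Shelekhov, \emph{Geometry and algebra of multidimensional three-webs}, Kluwer, 1992.
\bibitem{A} V.~I. Arnold, \emph{Geometrical methods in the theory of ordinary differential equations}, 2nd ed., Springer, 1988.
\bibitem{B} F. Bernicot, \emph{Local estimates and global continuities in Lebesgue spaces for bilinear operators}, Anal. PDE \textbf{1} (2008), 1--27.
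\bibitem{C} M. Christ, \emph{On trilinear oscillatory integral inequalities and related topics}, arXiv:2007.12753.
\bibitem{CLTT} M. Christ, X. Li, T. Tao and C. Thiele, \emph{On multilinear oscillatory integrals, nonsingular and singular}, Duke Math. J. \textbf{130} (2005), 321--351.
\bibitem{CNSW} M. Christ, A. Nagel, E.~M. Stein and S. Wainger, \emph{Singular and maximal Radon transforms: analysis and geometry}, Ann. of Math. \textbf{150} (1999), 489--577.
\bibitem{CZ} M. Christ and Z. Zhou, \emph{A class of singular bilinear maximal functions}, arXiv:2203.16725.
\bibitem{DPT} C. Demeter, M. Pramanik and C. Thiele, \emph{Multilinear singular operators with fractional rank}, Pacific J. Math. \textbf{246} (2010), 293--324.
\bibitem{DT} C. Demeter and C. Thiele, \emph{On the two-dimensional bilinear Hilbert transform}, Amer. J. Math. \textbf{132} (2010), 201--256.
\bibitem{F} G.~B. Folland, \emph{Harmonic analysis in phase space}, Princeton University Press, 1989.
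\bibitem{GL} A. Gaitan and V. Lie, \emph{Non-zero to zero curvature transition: operators along hybrid curves with no quadratic (quasi-)resonances}, Adv. Math. \textbf{478} (2025), 110356.
\bibitem{GiP} N. Gismondi and M. Pathak, \emph{Bilinear operators along variable curves}, arXiv:2610.40472.
\bibitem{GP} L. Grafakos and M.~M. Peloso, \emph{Bilinear Fourier integral operators}, J. Pseudo-Differ. Oper. Appl. \textbf{1} (2010), 161--182.
\bibitem{H} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.
\bibitem{KMT} T. Kato, A. Miyachi and N. Tomita, \emph{Estimates for some bilinear wave operators}, arXiv:2305.17870.
\bibitem{LT1} M. Lacey and C. Thiele, \emph{$L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$}, Ann. of Math. \textbf{146} (1997), 693--724.
\bibitem{LT2} M. Lacey and C. Thiele, \emph{On Calder\'on's conjecture}, Ann. of Math. \textbf{149} (1999), 475--496.
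\bibitem{Li} X. Li, \emph{Bilinear Hilbert transforms along curves I: the monomial case}, Anal. PDE \textbf{6} (2013), 197--220.
\bibitem{Lie1} V. Lie, \emph{On the boundedness of the bilinear Hilbert transform along ``non-flat'' smooth curves. The Banach triangle case}, arXiv:1512.09356.
\bibitem{Lie2} V. Lie, \emph{The bilinear Hilbert transform and maximal function along hybrid curves. The quadratic (quasi) resonant setting}, arXiv:2612.00651.
\bibitem{MTT} C. Muscalu, T. Tao and C. Thiele, \emph{Multi-linear operators given by singular multipliers}, J. Amer. Math. Soc. \textbf{15} (2002), 469--496.
\bibitem{NW} A. Nagel and S. Wainger, \emph{Hilbert transforms associated with plane curves}, Trans. Amer. Math. Soc. \textbf{223} (1976), 235--252.
\bibitem{PT} M. Pramanik and E. Terwilleger, \emph{A weak $L^2$ estimate for a maximal dyadic sum operator on $\R^n$}, Illinois J. Math. \textbf{47} (2003), 775--813.
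\bibitem{RiS} F. Ricci and E.~M. Stein, \emph{Harmonic analysis on nilpotent groups and singular integrals I. Oscillatory integrals}, J. Funct. Anal. \textbf{73} (1987), 179--194.
\bibitem{RRS} S. Rodr\'iguez-L\'opez, D. Rule and W. Staubach, \emph{A Seeger--Sogge--Stein theorem for bilinear Fourier integral operators}, Adv. Math. \textbf{264} (2014), 1--54.
\bibitem{RRS2} S. Rodr\'iguez-L\'opez, D. Rule and W. Staubach, \emph{Global boundedness of multilinear Fourier integral operators}, arXiv:1910.05824.
\bibitem{SSS} A. Seeger, C.~D. Sogge and E.~M. Stein, \emph{Regularity properties of Fourier integral operators}, Ann. of Math. \textbf{134} (1991), 231--251.
\bibitem{SSt} E.~M. Stein and B. Street, \emph{Multi-parameter singular Radon transforms III: real analytic surfaces}, Adv. Math. \textbf{229} (2012), 2210--2238.
\bibitem{SW} E.~M. Stein and S. Wainger, \emph{Oscillatory integrals related to Carleson's theorem}, Math. Res. Lett. \textbf{8} (2001), 789--800.
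\bibitem{T} C. Thiele, \emph{Wave packet analysis}, CBMS Regional Conference Series in Mathematics \textbf{105}, American Mathematical Society, 2006.
\end{thebibliography}

\end{document}
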